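\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title{The height of Pratt trees and the iterates of Carmichael's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ford, Konyagin and Luca conjectured that the longest prime chain ending at a typical prime $p$ has $e\log\log p-\frac32\log\log\log p+O(1)$ terms. We prove the lower bound. For chains of primes exceeding $y$ we prove both of the predicted bounds, uniformly down to $y=\exp((\log\log p)^{1000})$. This determines, up to a bounded error, how many iterations of Carmichael's or Euler's function remove all prime factors above $y$ from a typical integer. We also show that the full conjecture would improve the trivial bound for the length of every prime chain.
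\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Carmichael's function $\lambda(n)$ is the exponent of the group $(\mathbb Z/n\mathbb Z)^*$. We write $\lambda_k$ and $\phi_k$ for the $k$th iterates of $\lambda$ and of Euler's function, and $\log_k$ for the $k$th iterate of the logarithm. The prime factors of $\lambda_k(n)$ and $\phi_k(n)$ are governed by prime chains. For primes $q,p$, write $q\prec p$ if $q\mid p-1$, and call this relation a \emph{link}. A \emph{chain} of length $k$ is a sequence of primes $p_1\prec\cdots\prec p_k$. The chains ending at $p$ form the Pratt tree of $p$ \cite{Pratt}, and the greatest of their lengths is the \emph{height} $H(p)$.

These trees are the main tool of Ford and Luca \cite{FL} in their study of the equation $\lambda(x)=n$. Their count of chains comes from Ford, Konyagin and Luca \cite{FKL}, who also compared the tree with a branching random walk and were led to the following prediction.

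\begin{conj}\label{conj}
We have $H(p)=e\log_2p-\frac32\log_3p+E(p)$, where the proportion of primes $p\le x$ with $|E(p)|>z$ tends to $0$ as $z\to\infty$, uniformly in $x$. In particular, $H(p)$ has normal order $e\log_2p$.
\end{conj}

Let $L(n)$ be the least $k$ with $\lambda_k(n)=1$. Martin and Pomerance \cite{MP} asked for its normal order, and Harland \cite{Har} conjectured that this is $e\log_2n$.

K\'atai \cite{Ka} showed that $H(p)\gg\log_2p$ for almost all $p$. In \cite{FKL} it is proved that
\[
0.94\log_2p\le H(p)\le(\log p)^{0.9503}
\]
for almost all $p$, and that the Elliott--Halberstam conjecture allows any constant less than $e$ on the left. Addario-Berry and Ford \cite{AF} established the term $\frac32\log_3p$ in the probabilistic model. Recently OpenAI \cite{OA} proved that the first generation of the tree obeys the Poisson--Dirichlet law assumed in that model. The height, however, depends on about $\log_2p$ generations and on very sparse sets of primes.

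Put
\[
h(T)=eT-\tfrac32\log T .
\]
In the theorems below, $c$ is a positive absolute constant, the implied constants are absolute, and $x$ is large. We first prove the lower bound in Conjecture \ref{conj}.

\begin{thm}\label{thm:lower}
Let $0\le z\le\log_2x$. Then $H(p)\ge h(\log_2x)-z$ for all but $O(e^{-cz}\pi(x))$ primes $p\le x$, and $L(n)\ge h(\log_2x)-z$ for all but $O(e^{-cz}x)$ integers $n\le x$.
\end{thm}

Let $H(p;y)$ be the greatest length of a chain that ends at $p$ and consists of primes exceeding $y$, with $H(p;y)=0$ if $p\le y$. For instance, the chain $2\prec3\prec7\prec29\prec59$ gives $H(59)=5$ and $H(59;5)=3$. For an integer $n$ put $H(n;y)=\max_{p\mid n}H(p;y)$. Our main theorem says that the prediction of the model is correct on both sides, once the very smallest primes are deleted from the tree.

\begin{thm}\label{thm:main}
Suppose that
\be\label{range}
\exp\big((\log_2x)^{1000}\big)\le y\le x^{1/e},\qquad T=\log_2x-\log_2y,\qquad 0\le z\le\log_2x .
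\ee
Then
\[
\big|H(p;y)-eT+\tfrac32\log T\big|\le z
\]
for all but $O(e^{-cz}\pi(x))$ primes $p\le x$. The same inequality holds for $H(n;y)$ for all but $O(e^{-cz}x)$ integers $n\le x$.
\end{thm}

For the smallest $y$ in \eqref{range}, this gives $H(p;y)=e\log_2p+O(\log_3p)$ for almost all $p\le x$. We have not optimized the exponent $1000$.

\begin{thm}\label{thm:iter}
Assume \eqref{range}. For all but $O(e^{-cz}x)$ integers $n\le x$, the least $k$ for which $\lambda_k(n)$ has no prime factor exceeding $y$ differs from $h(T)$ by at most $z$. The same is true with $\phi_k$ in place of $\lambda_k$.
\end{thm}

Thus, for $1\le k\le e\log_2x-3000\log_3x$, the logarithm of the largest prime factor of $\lambda_k(n)$ or $\phi_k(n)$ has order
\[
e^{-k/e}k^{-3/(2e)}\log n
\]
for all but an arbitrarily small proportion of $n\le x$. Erd\H os, Granville, Pomerance and Spiro \cite{EGPS} conjectured that for $\phi_k$ it is typically $o(\log n)$ as $k\to\infty$, and this was proved in \cite{FKL}. Theorem \ref{thm:iter} gives the true rate.

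We do not prove the upper bound in Conjecture \ref{conj} for the whole tree. Our last theorem shows that the small primes are a real obstacle.

\begin{thm}\label{thm:obs}
If $H(p)$ has normal order $e\log_2p$, then $H(q)\le(1+o(1))\log q$ as $q\to\infty$ through all primes.
\end{thm}

As far as we know, the constant in the trivial bound $H(q)\le1+\log q/\log2$ has never been improved. The conclusion of Theorem \ref{thm:obs} would imply, for example, that for every large prime $p$ a Cunningham chain $p,2p+1,4p+3,\dots$ has at most $3.26\log p$ terms.

The proofs have one recent input, a theorem of Hughes \cite{Hu} stated as Lemma \ref{hughes} below. It is proved by the determinant method, which originates in \cite{OA} and was developed by L\"u, Wang and Wu. At present \cite{Hu} is a preprint; its author reports a formal verification of this theorem from classical results. All four of our theorems depend on it.

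From this input we deduce that a suitably weighted chain moves like a random walk with exponential steps, provided that its links are ``regular''. The term $\frac32\log T$ then comes from barrier arguments of the kind introduced by Bramson \cite{Br}; our barriers follow A\"{\i}d\'ekon and Shi \cite{AS} and Mallein \cite{Ma}. The main difficulty in the upper bound lies with links such as $q\prec2q+1$, for which no asymptotic formula is available. A sieve loses a constant factor at each of these, and one constant factor per generation would already destroy the constant $e$. We show that all chains containing an irregular link are together negligible (Lemma \ref{irreg}).

\bigskip

{\bf Notation.} We reserve $p,q,r$ for primes. The \emph{multiplier} of a link $q\prec p$ is $(p-1)/q$. We put
\[
t(p)=\log_2p,\qquad v(q,p)=e\,(t(p)-t(q)),\qquad \delta(q)=(\log q)^{-1/200}.
\]
The \emph{mass} of a set $\cA$ of primes is $\mu(\cA)=\sum_{p\in\cA}1/p$. The constants $c$ and $C$ may change from line to line. We use the standard sieve bounds of \cite{HR,IK} freely, and in particular the following two. The Brun--Titchmarsh inequality gives
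\be\label{BT}
\sum_{p\le x,\ d\mid p-1}\frac1p\ll\frac{\log_2x}{\phi(d)} .
\ee
By Brun's sieve, for any set $\cA$ of primes up to $x$,
\be\label{brun}
\begin{split}
\#\{n\le x: r\nmid n\text{ for all }r\in\cA\}&\ll e^{-\mu(\cA)}x,\\
\#\{p\le x: r\nmid p-1\text{ for all }r\in\cA\}&\ll e^{-\mu(\cA)}\pi(x).
\end{split}
\ee

\bigskip

Section \ref{sec:lower} contains the proof of Theorem \ref{thm:lower} and of the lower bound in Theorem \ref{thm:main}. The upper bound is proved in Section \ref{sec:upper}, and Theorems \ref{thm:iter} and \ref{thm:obs} in the last two sections.

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

We begin with the theorem of Hughes. Let $X$ be large, $\cL=\log X$ and $w_i=16^{i-1}\cL^{1/8}$. Let $J$ be the largest integer with $2w_J\le\cL^{1/4}$, so that $2^J\asymp\cL^{1/32}$. For $1\le i\le J$, let $\cP_i$ be the set of primes in $(e^{w_i},e^{2w_i}]$. For $I\subseteq\{1,\dots,J\}$, let $A_I$ be the set of products of one prime from each $\cP_i$ with $i\in I$. Put $w=\exp(\cL^{1/10})$ and
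\[
\Lambda_w(n)=\prod_{r\le w}\frac r{r-1}\,1_{r\nmid n}.
\]
The following is \cite[Theorem 12]{Hu} with $c=2$, $\vartheta=\frac14$, $\kappa=\frac18$, $\nu=-1$ and $\xi=1$.

\begin{lem}\label{hughes}
For every $A>0$ there is an integer $K$ such that, uniformly for $|I|=K$,
\[
\sum_{b\ge1}\Bigg|\sum_{\substack{a\in A_I\\X<ab+1\le2X}}(\Lambda-\Lambda_w)(ab+1)\Bigg|\ll_AX\cL^{-A}.
\]
\end{lem}

We need a consequence with a power of the logarithm saved in the error term, and an arbitrary power saved in the exceptional set (compare \cite[Corollary 13]{Hu}). Put $U(q)=q\exp((\log q)^{0.99})$. Let $\cE$ consist of the primes below a large absolute constant, together with the primes $q$ for which
\be\label{equi}
\Bigg|\sum_{\substack{q\prec p,\ p>U(q)\\t(p)\le t(q)+s}}\frac qp-s\Bigg|\le2\delta(q)^2
\ee
fails for some $s\in[0,t(q)]$.

\begin{lem}\label{exc}
For every $A>0$ and $Q\ge3$ we have $\mu(\cE\cap(Q,\infty))\ll_A(\log Q)^{-A}$.
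\end{lem}

\begin{proof}
Take $A>3$ and the corresponding $K$. Constants in this proof may depend on $A$. Let $\omega_i(m)$ be the number of primes of $\cP_i$ dividing $m$, and say that $m$ \emph{meets} $\cP_i$ if $\omega_i(m)>0$. As in \cite[Lemma 14]{Hu}, put
\[
\rho_I(b)=\prod_{i\in I}\frac1{1+\omega_i(b)}\prod_{\substack{j<\max I\\j\notin I}}1_{\omega_j(b)=0},\qquad
G(m)=\sum_{|I|=K}\ \sum_{\substack{a\in A_I\\a\mid m}}\rho_I(m/a).
\]
The only $I$ that can contribute consists of the first $K$ indices $i$ for which $m$ meets $\cP_i$. Hence $0\le G\le1$. Moreover $G(m)=1$ unless $m$ meets fewer than $K$ of the $\cP_i$, or is divisible by the square of one of their primes.

Consider the primes $q$ with
\be\label{Xrange}
U(q)/2\le X\le\exp((\log q)^2).
\ee
These exceed $w$ and all primes of the $\cP_i$, so $G(qm)=G(m)$. Let $\Lambda'$ be the restriction of $\Lambda$ to the primes, and put
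\[
\Delta(X,q)=\sum_{X<qm+1\le2X}G(qm)(\Lambda'-\Lambda_w)(qm+1).
\]
If $qm=ab$ with $a\in A_I$, then $q\mid b$. Each $b$ has $O(\cL)$ prime factors, there are $O(\cL)$ sets $I$, and proper prime powers contribute $O(X^{1/2}\cL^2)$ in all. So Lemma \ref{hughes} gives
\be\label{Dsum}
\sum_q|\Delta(X,q)|\ll X\cL^{2-A}.
\ee

Now fix $q$ and put $M=X/q$. By \eqref{Xrange}, $\log M\gg\cL^{0.99}$. The fundamental lemma of the sieve gives
\[
\sum_{X<qm+1\le2X}\Lambda_w(qm+1)=M(1+O(1/\cL)).
\]
We have $\prod_{r\in\cP_i}(1-1/r)=\frac12+O(1/w_i)$. Apply Brun's sieve to $m$ and $qm+1$ simultaneously, sifting the latter up to $w$ for $\Lambda_w$ and up to $M^{1/2}$ for $\Lambda'$. The sum of $(\Lambda'+\Lambda_w)(qm+1)$ over the $m$ meeting fewer than $K$ of the $\cP_i$ is then
\[
\ll J^K2^{-J}\frac{\cL}{\log M}\,M\ll M\cL^{-1/50}.
\]
The $m$ divisible by the square of a prime from some $\cP_i$ contribute $O(M\cL\exp(-\cL^{1/8}))$. Therefore
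\be\label{theta}
\sum_{X<p\le2X,\ q\prec p}\log p=\frac Xq\big(1+O(\cL^{-1/50})\big)+\Delta(X,q).
\ee

Let $D(q)=q\int|\Delta(X,q)|X^{-2}\,dX$, the integral being over the range \eqref{Xrange}. By \eqref{Dsum}, the primes $q>Q$ with $D(q)>1$ have mass $O((\log Q)^{3-A})$. Suppose that $D(q)\le1$ and $U=U(q)\le V\le\exp((\log q)^2)$. Since $1/p=\int_{p/2}^pX^{-2}\,dX$, integrating \eqref{theta} over $[U,V/2]$ and over $[U/2,V]$ shows that
\[
\sum_{U<p\le V,\ q\prec p}\frac{q\log p}p=\big(1+O((\log q)^{-1/50})\big)\log(V/U)+O(1).
\]
By partial summation, the corresponding sum of $q/p$ is $\log_2V-\log_2U+o(\delta(q)^2)$. As $0\le\log_2U-t(q)\le\delta(q)^2$, we obtain \eqref{equi} when $q$ is large. Since $A$ is arbitrary, the lemma follows.
\end{proof}

Define the \emph{weight} of a link $q\prec p$, and of a chain $\pi=(p_0\prec\cdots\prec p_k)$, by
\be\label{weight}
W(q,p)=e^{1-v(q,p)}\frac qp,\qquad
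W(\pi)=\frac1{p_0}\prod_{i=1}^kW(p_{i-1},p_i)=\frac{e^{k-v(p_0,p_k)}}{p_k}.
\ee
Call the link \emph{regular} if $q\notin\cE$, $p>U(q)$ and $e^{-v(q,p)}\ge\delta(q)$. A chain is regular if all its links are. Let $E_1,E_2,\dots$ be independent exponential random variables of mean $1$, and put
\[
S_j=\sum_{i\le j}(1-E_i),\qquad S_0=0.
\]

\begin{lem}\label{couple}
Let $q\notin\cE$. To the regular links $q\prec p$ one can assign disjoint intervals $I(q,p)\subset(0,\infty)$ such that $\PP(E_1\in I(q,p))=W(q,p)$ and every point of $I(q,p)$ is $v(q,p)+O(\delta(q))$. The probability that $E_1$ lies in none of these intervals is $O(\delta(q))$.
\end{lem}

\begin{proof}
Write $\delta=\delta(q)$. By \eqref{equi} and partial summation,
\be\label{cdf}
\sum_{\substack{q\prec p\text{ regular}\\v(q,p)\le v}}W(q,p)=1-e^{-v}+O(\delta^2)\qquad(\delta\le e^{-v}\le1).
\ee
The total weight is thus $1-\delta+O(\delta^2)<1$. Starting from $0$, lay down consecutive intervals with the required probabilities, in increasing order of $p$. For $u\in I(q,p)$, \eqref{cdf} gives $e^{-u}=e^{-v(q,p)}+O(\delta^2)=e^{-v(q,p)}(1+O(\delta))$.
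\end{proof}

Consequently, the regular chains with $k$ links and a given first term $p_0$ correspond to disjoint events $\{E_i\in I(p_{i-1},p_i),\ 1\le i\le k\}$. The event corresponding to $\pi$ has probability $p_0W(\pi)$, and on it
\be\label{track}
S_j=j-v(p_0,p_j)+O\Big(\sum_{i<j}\delta(p_i)\Big)\qquad(0\le j\le k).
\ee
We shall need two known estimates for the walk.

\begin{lem}\label{walk}
{\rm(i)} Let $k\ge0$ and $u,u'\ge0$, and let $I$ be an interval of length $1$. The probability that $S_k\in I$ and
\[
S_i\ge-u-2\log(i+1),\qquad S_{k-i}-S_k\ge-u'-2\log(i+1)\qquad(0\le i\le k/3)
\]
is $O((1+u)^2(1+u')^2(k+1)^{-3/2})$.

{\rm(ii)} There is a constant $C_1>0$ with the following property. Let $N$ be large and even, and let $0\le a\le(\log N)^2$. Put $b_j=-C_1$ for $j<N/2$ and $b_j=-a-C_1$ for $j\ge N/2$. Then the event
\[
F=\{S_j\ge b_j\ (0\le j\le N),\ S_N\le-a\}
\]
has probability $\gg N^{-3/2}$.
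\end{lem}

\begin{proof}
We have $\PP(S_k\in I)\ll(k+1)^{-1/2}$. By Kozlov's estimate \cite{Ko}, each of the walks $\pm S$ stays at or above $-u$ for $k$ steps with probability $O((1+u)(k+1)^{-1/2})$. Apply these bounds to the first, middle and last thirds of the walk. This proves (i), for either sign, without the logarithmic terms and with $(1+u)(1+u')$ as the factor.

To admit the logarithms, it suffices to show that $\pm S_i\ge-u-2\log(i+1)$ for all $i\le k$ with probability $O((1+u)^2(k+1)^{-1/2})$. Distinguish cases according to the time $j$ at which the walk is least. The bounds just obtained show that this probability is
\[
\ll\sum_{j\le k}\frac{(1+u+\log(j+1))^2}{(j+1)^{3/2}(k-j+1)^{1/2}}\ll\frac{(1+u)^2}{(k+1)^{1/2}} .
\]

For (ii), let $S_i'=S_{N-i}-S_N$, which is again a centred walk of finite variance. By an estimate of A\"{\i}d\'ekon and Shi \cite{AS} (see also \cite[Appendix A]{Shi}), for suitable $C_1$ it satisfies
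\[
\min_{i\le N/2}S'_i\ge0,\qquad\min_{N/2<i\le N}S_i'\ge a,\qquad S_N'\le a+C_1
\]
with probability $\gg N^{-3/2}$. These conditions imply $F$.
\end{proof}

The next lemma will ensure that different chains seldom end at the same prime.

\begin{lem}\label{overlap}
Let $q\notin\cE$ and $\xi>0$. Let $\cG$ be a set of primes with $\mu\{r\in\cG:v(q,r)\le v\}\le\xi e^v$ for all $v\ge0$. The regular links $q\prec p$ whose multiplier has a prime factor in $\cG$ have total weight $O(\xi^{1/4}+\delta(q))$.
\end{lem}

\begin{proof}
Let $\cA$ be any set of primes, let $M$ be large, and put $\gamma=\mu(\cA)^{1/2}+1/\log M$. We claim that
\be\label{two}
\#\{M<m\le2M:qm+1\text{ is prime},\ r\mid m\text{ for some }r\in\cA\}\ll\frac{\gamma M}{\log M}.
\ee
For $\gamma>\frac12$ this follows from the Brun--Titchmarsh inequality. Otherwise, that inequality with modulus $qr$ bounds the contribution of $r\le M^{1-\gamma}$ by $O(\mu(\cA)M/(\gamma\log M))$. If $r>M^{1-\gamma}$, write $m=dr$ with $d\le2M^\gamma$ and forget that $r\in\cA$. Sieving $r$ and $qdr+1$ leaves $O(M/(\phi(d)\log^2M))$ choices for $r$. Summation over $d$ gives \eqref{two}.

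We may assume that $\xi<1$. By \eqref{cdf}, the links with $v(q,p)\le\xi^{1/4}$ have weight $O(\xi^{1/4}+\delta(q))$. Consider the other links with $i\le v(q,p)<i+1$, where $i\ge0$ is an integer. Their multipliers lie in $O(e^{i/e}\log q)$ dyadic intervals $(M,2M]$, and for each of these
\[
\log M\gg\xi^{1/4}e^{i/e}\log q,\qquad\log M\gg(\log q)^{0.99}.
\]
Apply \eqref{two} with $\cA=\{r\in\cG:v(q,r)\le i+1\}$. The weight of these links is
\[
\ll e^{-i}\sum_M\bigg(\frac{(\xi e^i)^{1/2}}{\log M}+\frac1{\log^2M}\bigg)\ll e^{-i/2}\xi^{1/4}+e^{-i}\delta(q),
\]
and it remains to sum over $i$.
\end{proof}

Say that a set of primes is \emph{at level} $t_0$ if its members satisfy $t_0<t(p)\le t_0+\frac13$.

\begin{lem}\label{grow}
There are absolute constants $0<\eta<\frac14$, $C_2$ and $N_0$ with the following property. Let $N\ge N_0$ be even and $0\le a\le(\log N)^2$. Let $\eps>0$, and let $t_0$ be large in terms of $\eps$. Suppose that $\cG_0$ is at level $t_0$ and that its mass $\sigma$ satisfies
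\[
\sigma\ge e^{-t_0/\eps},\qquad\sigma\max(1,e^aN^{-3/2})\le\eta .
\]
Consider the primes $p$ with $|e(t(p)-t_0)-N-a|\le C_2$ which end a chain of $N$ links beginning in $\cG_0$. Their mass is $\gg\sigma e^aN^{-3/2}$, with an absolute implied constant.
\end{lem}

\begin{proof}
Take $b_j$ and $F$ from Lemma \ref{walk}, and put
\[
R_j(p)=j-e(t(p)-t_0),\qquad D_j=S_j-b_j.
\]
For $1\le j\le N$, let $\cG_j$ be the set of primes $p$ such that $t(p)\ge j/4$, $R_j(p)\ge b_j-1$, exactly one $q\in\cG_{j-1}$ divides $p-1$, and the link $q\prec p$ is regular. Note that
\be\label{tlow}
t(p)\ge t_0/2+j/8\qquad(p\in\cG_j).
\ee

Choose $p_0\in\cG_0$ with probability $1/(\sigma p_0)$, independently of the $E_i$. Given $p_j\in\cG_j$, let $p_{j+1}$ be the prime with $E_{j+1}\in I(p_j,p_{j+1})$, if there is one. We say that the process \emph{survives to time $j$} if $p_0,\dots,p_j$ exist and lie in $\cG_0,\dots,\cG_j$ respectively. Since $e/3<1$ and $t_0$ is large, \eqref{track} and \eqref{tlow} give $|S_j-R_j(p_j)|\le1$ whenever $p_j$ exists. Each $p\in\cG_j$ ends exactly one chain through $\cG_0,\dots,\cG_j$. So, by \eqref{weight},
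\be\label{law}
\PP(\text{survival to time }j,\ p_j=p)\asymp\frac{e^{R_j(p)}}{\sigma p}\qquad(p\in\cG_j).
\ee

The sequence $b_i$ is non-increasing, and it is constant for $i\le N/3$. Hence Lemma \ref{walk}(i) gives
\be\label{past}
\PP(D_i\ge-2\ (i\le j),\ u\le D_j\le u+1)\ll(4+u)^2(j+1)^{-3/2}\qquad(u\ge-2).
\ee
Survival to time $j$ implies that $D_i\ge-2$ for $i\le j$. From \eqref{law}, \eqref{past} and the upper bound on $\sigma$ we obtain, for every real $u$,
\be\label{mass}
\mu\{p\in\cG_j:R_j(p)\ge b_j+u\}\ll\sigma e^{-b_j}(j+1)^{-3/2}e^{-u/2}\ll\eta e^{-u/2}.
\ee
Next let $j<N$, and condition on $p_0,E_1,\dots,E_{j+1}$, with $D_j\ge0$. Since $S_{j+1}\le S_j+1$, Lemma \ref{walk}(i) applied to the remaining steps shows that the conditional probability of $F$ is
\be\label{future}
\ll(1+D_j)^2g_j,\qquad\text{where }g_j=\frac{(1+a1_{N/5<j<N/2})^2}{(N-j)^{3/2}} .
\ee

Suppose that $F$ occurs and that the process survives to time $j$ but not to time $j+1$. If $p_{j+1}$ exists, then $R_{j+1}(p_{j+1})\ge S_{j+1}-1\ge b_{j+1}-1$. So one of the following must happen.

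(a) We have $p_j\in\cE$. By \eqref{law}, \eqref{tlow} and Lemma \ref{exc} with $A=16+4/\eps$, this has probability $O(e^{-t_0-j})$.

(b) We have $p_j\notin\cE$, but $p_{j+1}$ does not exist. By Lemma \ref{couple} and \eqref{tlow}, this has probability $O(e^{-c(t_0+j)})$.

(c) We have $t(p_{j+1})<(j+1)/4$. Then $j+1>4t_0$ and $S_{j+1}\ge0.3(j+1)$. By Chernoff's bound, this has probability $O(e^{-c(t_0+j)})$.

(d) The multiplier of $p_j\prec p_{j+1}$ has a prime factor in $\cG_j$. By \eqref{mass}, Lemma \ref{overlap} applies with $q=p_j$, $\cG=\cG_j$ and $\xi=C\eta e^{-D_j/2}$. Given the process up to time $j$, this case therefore has probability $O(\eta^{1/4}e^{-D_j/8}+e^{-c(t_0+j)})$.

We have $1+D_j\ll j+1$ and $g_j\ll(j+1)^2N^{-3/2}$. By \eqref{past} and \eqref{future}, the probability that $F$ occurs without survival to time $N$ is thus
\[
\ll N^{-3/2}\sum_{j<N}(j+1)^4e^{-c(t_0+j)}+\eta^{1/4}\sum_{j<N}\frac{g_j}{(j+1)^{3/2}}
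\ll(e^{-ct_0}+\eta^{1/4})N^{-3/2}.
\]
For small $\eta$ and large $t_0$ this is at most $\frac12\PP(F)$. So, with probability $\gg N^{-3/2}$, the process survives to time $N$ and $|R_N(p_N)+a|\le C_1+1$. The lemma now follows from \eqref{law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower} and of the lower bound in Theorem \ref{thm:main}]
For Theorem \ref{thm:main}, put $t_0=\log_2y$. For Theorem \ref{thm:lower}, put $y=1$ and $T=\log_2x$, and let $t_0$ be a large constant. In either case $t_0+T\le\log_2x+O(1)$. We may assume that $z$ is large and that $z\le h(T)$.

Choose $\cG_0$ at level $t_0$ with mass between $\eta/2$ and $\eta$. For each even $N$ in $[h(T)-z/2,\,h(T)-z/4]$, apply Lemma \ref{grow} with $\eps=1$ and $a=\frac32\log N$. We obtain a set of mass $\gg1$, whose members $r$ satisfy $H(r;y)>N$ and
\[
e(t(r)-t_0)=N+\tfrac32\log N+O(1)\le eT-z/4+O(1).
\]
Thus $r\le x$, and any prime belongs to $O(1)$ of these sets. Their union $\cA$ therefore has mass $\gg z$. If $n$ has a prime factor in $\cA$, then $H(n;y)\ge h(T)-z$; and if $p-1$ has one, then $H(p;y)\ge h(T)-z$. The exceptions are bounded by \eqref{brun}.

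Finally, if $q_k\prec\cdots\prec q_1$ and $q_1\mid n$, then $q_j\mid\lambda_{j-1}(n)$ for each $j$. Hence $L(n)\ge H(n;1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:upper}

Put $\ell=\log_2x$ and $y_0=\exp(\ell^{1000})$. In this section all chains lie in $(y_0,x]$ and have at most $4\ell$ links. Note that $\delta(q)\le\ell^{-5}$ for $q>y_0$.

Lemma \ref{exc} is too weak for primes near $y_0$, since $\log y_0$ is only a power of $\ell$. We supplement it with an upper bound which has very few exceptions. This is a form of Hooley's Brun--Titchmarsh inequality for almost all moduli \cite{Ho}.

\begin{lem}\label{hooley}
There is a set $\cF$ of primes with $\mu(\cF)\le\exp(-\ell^2/2)$ and the following property. If $q\in(y_0,x]$ is not in $\cF$, and $M\ge\exp(\ell^2)$ is a power of $2$, then
\be\label{hoo}
\#\{m\le M:qm+1\text{ is prime}\}\ll\frac M{\log(qM)} .
\ee
\end{lem}

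\begin{proof}
For $M>q$ this is the Brun--Titchmarsh inequality. So let $Q<q\le2Q$ and $M\le2Q$, where $Q\in[y_0/2,x]$ is a power of $2$. Let $\beta_d$ be upper bound sieve weights supported on $d\le D=Q^{1/3}$, with $|\beta_d|\le1$ and $\sum\beta_d/d\ll1/\log Q$. The left side of \eqref{hoo} is at most
\[
\sum_{m\le M}\sum_{d\mid qm+1}\beta_d=\sum_{d\le D}\frac{\beta_d}{\phi(d)}\sum_{\chi\bmod d}\chi(-q)\sum_{m\le M}\chi(m).
\]
The principal characters contribute $M\sum\beta_d/d+O(\log^2x)\ll M/\log Q$. The others contribute
\[
Z(q)=\sum_{1<f\le D}\ \sideset{}{^*}\sum_{\chi\bmod f}b(\chi)\chi(-q),\qquad
b(\chi)=\sum_{g\le D/f}\frac{\beta_{fg}}{\phi(fg)}\sum_{\substack{m\le M\\(m,g)=1}}\chi(m),
\]
where the star restricts the sum to primitive characters. Discarding complete periods and using orthogonality, we have $\sum^*_{\chi\bmod f}|\sum_{m\le Y}\chi(m)|^2\le\phi(f)Y$. Remove the condition $(m,g)=1$ by M\"obius inversion and apply Minkowski's inequality. This gives
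\[
\sideset{}{^*}\sum_{\chi\bmod f}|b(\chi)|^2\le\frac M{\phi(f)}\Big(\sum_{g\le D}\frac{\tau(g)}{\phi(g)}\Big)^2\ll\frac{M\log^4x}{\phi(f)}.
\]
By the dual form of the large sieve inequality, $\sum_{Q<q\le2Q}|Z(q)|^2\ll QM\log^5x$. So the primes $q\in(Q,2Q]$ with $|Z(q)|>M/\log x$ have mass $O(M^{-1}\log^7x)$. Let $\cF$ be the union of these sets over the $O(\log^2x)$ pairs $Q,M$.
\end{proof}

Call a link with multiplier $m$ \emph{tiny} if $\log m\le\ell^2$, \emph{medium} if $\ell^2<\log m\le\ell^{30}$, and \emph{large} otherwise. A \emph{run} is a chain with no large link. Regular links are large.

Nothing useful can be said about the tiny links leaving an individual prime. We shall instead sieve over the multiplier of the preceding large link. That loses a little at the medium links, but the loss is outweighed by the gain from Lemma \ref{hooley}.

\begin{lem}\label{runs}
Summing over runs $p_0\prec\cdots\prec p_k$ with $k\ge1$ that avoid $\cF$, we have
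\[
\sum\frac{e^{2k}}{p_k}\ll\ell^{-8}.
\]
For any $q\in(y_0,x]$, the sum of $e^{2k}q/p_k$ over those runs for which $q\prec p_0$ is a large link is also $O(\ell^{-8})$.
\end{lem}

\begin{proof}
Prescribe which links are tiny and which are medium. Suppose that there are $i$ of the former and $j$ of the latter, so that $i+j=k$. Let $\Sigma$ be the corresponding sum of $1/p_k$ or of $q/p_k$. We bound $\Sigma$ in two ways.

First, sum over one link at a time, starting with the last. The sum of $p_{\nu-1}/p_\nu$ over $p_\nu$ is at most $2\ell^2$ for a tiny link. For a medium link it is $O(\ell^{30}/\log y_0)$, by \eqref{hoo}. The final sum over $p_0$ is $O(\ell)$, by \eqref{BT}. Hence
\be\label{first}
\Sigma\le\ell^{2+3i-900j}.
\ee

Second, fix the multipliers $m_1,\dots,m_k$ of the run. Write $p_0=m$ in the first case and $p_0=qm+1$ in the second, so that $m>\exp(\ell^{30})$. Then $p_\nu=a_\nu m+b_\nu$ for $0\le\nu\le k$, with $1\le a_\nu\le x$ and $0\le b_\nu\le x$. The ratios $b_\nu/a_\nu$ are strictly increasing. Put $\rho=k+1$ and
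\[
\Delta=\rho!\prod_\nu a_\nu\prod_{\nu<\nu'}(a_\nu b_{\nu'}-a_{\nu'}b_\nu).
\]
Then $1\le\Delta\le x^{O(\ell^2)}$, so $\Delta/\phi(\Delta)\ll\ell$. If $M<m\le2M$, then $m$ avoids $\rho$ distinct classes modulo each prime $r\le\sqrt M$ not dividing $\Delta$. By the large sieve, there are at most $2M/G$ such $m$, where
\[
G=\sum_{\substack{d\le\sqrt M\text{ squarefree}\\(d,\Delta)=1}}\ \prod_{r\mid d}\frac\rho{r-\rho}
\ge\Bigg(\sum_{\substack{d\le M^{1/(2\rho)}\\(d,\Delta)=1}}\frac1d\Bigg)^\rho
\ge\Big(\frac{\phi(\Delta)\log M}{2\rho\Delta}\Big)^\rho\ge\Big(\frac{\log M}{C\ell^2}\Big)^{\rho}.
\]
Summing over powers of two $M\in[\frac12\exp(\ell^{30}),x]$, we get $\sum1/m\ll\ell^3(C\ell^{-28})^k$. Each term of $\Sigma$ is at most $1/(mm_1\cdots m_k)$. The sum of $1/m_\nu$ is at most $2\ell^2$ or $2\ell^{30}$, according to the type of the link. Hence
\be\label{second}
\Sigma\le\ell^{4-25i+3j}.
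\ee

The geometric mean of \eqref{first} and \eqref{second} gives $\Sigma\le\ell^{3-11k}$. There are $2^k$ choices of types, and $\sum_{k\ge1}(2e^2)^k\ell^{3-11k}\ll\ell^{-8}$.
\end{proof}

\begin{lem}\label{irreg}
The chains that are not regular have total weight $O(\ell^{-2})$.
\end{lem}

\begin{proof}
The tree of $p$ has $O(\log p)$ generations, and the product of the primes in any one generation is at most $p$. So $O(\log^2p)$ chains end at $p$. Cut a chain that meets $\cF$ at one of its members in $\cF$, and use \eqref{BT} for the later links. This shows that such chains have total weight
\[
\ll\mu(\cF)\,e^{4\ell}(\log x)^2(C\ell)^{4\ell}\ll\exp(-\ell^2/3).
\]
From now on all chains avoid $\cF$.

Cutting a chain just before each large link divides it into an initial run, which may be a single prime, followed by \emph{blocks}. A block begins at a prime $q$, and consists of one large link followed by a possibly empty sequence of tiny and medium links. Its weight is the product of the weights of its links. By \eqref{hoo} and dyadic summation, for $\theta\ge1$,
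\be\label{large}
\sum_{q\prec p\text{ large}}\frac qp\Big(\frac{\log q}{\log p}\Big)^\theta\ll\frac1\theta+\frac1{\log q},
\ee
with an absolute implied constant.

We first deal with chains that end in $\cE$. For the moment, give each link $q\prec p$ the value $e^2(q/p)(\log q/\log p)^B$, where $B$ is a large absolute constant. By \eqref{large} and Lemma \ref{runs}, the blocks beginning at any given prime have total value at most $\frac12$. The initial runs, counted with the factor $1/p_0$, have total value $O(\ell)$. Therefore
\be\label{crude}
\sum_{p_0\prec\cdots\prec p_k}\frac{e^{2k}}{p_k}\Big(\frac{\log p_0}{\log p_k}\Big)^B\ll\ell,
\ee
where $k$ varies. Recall that $W(\pi)\le e^k/p_k$. If $e^k\ge(\log p_k)^{2B}$, this is at most $1/\log y_0$ times the corresponding term of \eqref{crude}. The other chains ending in $\cE$ have weight
\[
\ll\sum_{p\in\cE,\ p>y_0}\frac{(\log p)^{2B+2}}p\ll\frac1{\log y_0},
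\]
by Lemma \ref{exc}. So the chains ending in $\cE$ have total weight $O(\ell/\log y_0)$.

By \eqref{large} and Lemma \ref{runs}, the blocks beginning at any $q$ have total weight $O(1)$. If $q\notin\cE$ we can say more. The blocks consisting of a single regular link have total weight at most $1$, by Lemma \ref{couple}. By \eqref{hoo}, the large links with $p\le U(q)$ have weight $O(\delta(q)^2)$, and those with $e^{-v(q,p)}<\delta(q)$ have weight $O(\delta(q))$. The blocks with more than one link have weight $O(\ell^{-8})$. Thus the blocks beginning at $q\notin\cE$, other than single regular links, have weight $O(\ell^{-5})$. In particular, for each $b\le4\ell$, the sequences of $b$ consecutive blocks which start at a given prime, none of them beginning in $\cE$, have total weight $O(1)$.

If some block of a chain begins in $\cE$, cut the chain at the start of the last such block. The total weight of these chains is $O(\ell^2/\log y_0)$. Any other chain that is not regular has a link in its initial run, or a block that is not a single regular link. Chains of the first kind have weight $O(\ell^{-8}\cdot\ell)$. For the second kind, we sum over the initial run, the number of blocks and the position of the offending block. Their weight is $O(\ell\cdot\ell\cdot\ell\cdot\ell^{-5})$.
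\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the upper bound remains. Let $\cU$ be the set of primes $q\le x$ with $H(q;y)\ge h(T)+z$. We show that
\be\label{U}
\mu(\cU)\ll(1+z)^2e^{-z}.
\ee
Put $N=\lceil h(T)+z\rceil$, so that $T\le N\le4\ell$, and let
\[
f_j=\frac32\log\frac{N+1}{N+1-j}-z\qquad(0\le j\le N).
\]
Each $q_1\in\cU$ ends a chain $q_N\prec\cdots\prec q_1$ with $q_N>y$. Put $V_0=0$ and $V_j=e(\ell-t(q_j))-j$ for $j\ge1$. Then $V_0\ge f_0$, while
\[
V_N<eT-N\le\tfrac32\log T-z\le f_N .
\]
Let $j$ be the first index with $V_j<f_j$. Since $V_j\ge V_{j-1}-1$ and $f_j-f_{j-i}\le\frac32\log(i+1)$, we have $f_j-3\le V_j<f_j$. For a given $j$, this confines $q_j$ to a set of mass $O(1)$. By \eqref{weight}, the chain $\pi=(q_j\prec\cdots\prec q_1)$ satisfies
\[
\frac1{q_1}=W(\pi)e^{V_j-V_1}\le W(\pi)e^{f_j-V_1}.
\]
Here $V_1\ge-1$ and $e^{f_j}\ll\ell^{3/2}e^{-z}$. By Lemma \ref{irreg}, the chains $\pi$ that are not regular contribute $O(e^{-z})$ to $\mu(\cU)$.

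Now fix $j$, $q_j$ and an integer $u\ge-1$, and consider the regular chains $\pi$ with $u\le V_1<u+1$. On the event corresponding to $\pi$, \eqref{track} gives $|S_i-(V_{j-i}-V_j)|\le1$ for $0\le i\le j-1$. Hence $S_{j-1}=u-f_j+O(1)$ and, for these $i$,
\[
S_i\ge-\tfrac32\log(i+1)-1,\qquad S_{j-1-i}-S_{j-1}\ge-z-u-6 .
\]
The events are disjoint, so by Lemma \ref{walk}(i) these chains have total weight $O((2+z+u)^2j^{-3/2}/q_j)$. Summing over $q_j$, $u$ and $j$, we find that the regular chains contribute
\[
\ll(1+z)^2\sum_{j=1}^N\frac{e^{f_j}}{j^{3/2}}=(1+z)^2e^{-z}\sum_{j=1}^N\Big(\frac{N+1}{j(N+1-j)}\Big)^{3/2}\ll(1+z)^2e^{-z}.
\]
This proves \eqref{U}.

At most $x\mu(\cU)$ integers $n\le x$ have $H(n;y)\ge h(T)+z$, as required. If $p\le x$ and $H(p;y)\ge h(T)+z+1$, then $p-1$ has a prime factor $q\in\cU$. Let $\gamma=\frac12e^{-z/3}$, and note that $\gamma\ge1/\log x$. By the Brun--Titchmarsh inequality, the primes $q\le x^{1-\gamma}$ account for $O(\gamma^{-1}\mu(\cU)\pi(x))$ values of $p$. If $q>x^{1-\gamma}$, then $p=dq+1$ with $d\le x^\gamma$, and the sieve leaves
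\[
\ll\sum_{d\le x^\gamma}\frac x{\phi(d)\log^2x}\ll\gamma\pi(x)
\]
values of $p$. By \eqref{U}, both bounds are $O(e^{-z/3}\pi(x))$.
\end{proof}

\section{Proof of Theorem \ref{thm:iter}}\label{sec:iter}

Again put $\ell=\log_2x$. Let $\mathcal Q_0$ be the set of prime factors of $n$ exceeding $y$. Let $\mathcal Q_{j+1}$ be the set of primes exceeding $y$ that divide $\prod_{p\in\mathcal Q_j}(p-1)$. Thus $H(n;y)$ is the least $j$ for which $\mathcal Q_j$ is empty.

Call $n$ \emph{simple} if no prime $r>y$ has $r^2\mid n$, or $r^2\mid\prod_{p\in\mathcal Q_j}(p-1)$ for some $j\le4\ell$. Suppose that $n$ is simple. Induction on $j\le4\ell$ shows that the parts of $\lambda_j(n)$ and of $\phi_j(n)$ composed of primes exceeding $y$ are both equal to $\prod_{p\in\mathcal Q_j}p$. By Theorem \ref{thm:main}, it therefore suffices to show that all but $O(x/\log x)$ integers $n\le x$ are simple.

Suppose that $n$ is not simple. Follow two occurrences of the offending prime $r$ towards $n$ until their chains merge. We obtain chains $r=r_0\prec\cdots\prec r_i$ and $r=r_0'\prec\cdots\prec r_i'$, with $i\ge0$, such that one of two things holds. Either $r_ir_i'\mid n$, or $r_ir_i'\mid p-1$ for a prime $p$ which begins a chain ending at a prime factor of $n$. There are $O(\ell)$ links in all. By repeated use of \eqref{BT}, the number of such $n\le x$ is at most
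\[
x\,(C\ell)^{O(\ell)}\sum_{r>y}\frac1{r^2}\ll\frac x{\log x},
\]
because $y\ge\exp(\ell^{1000})$. \qed

\section{Proof of Theorem \ref{thm:obs}}\label{sec:obs}

Suppose that $\gamma>0$ and that $H(q)\ge(1+\gamma)\log q$ for infinitely many primes $q$. Fix $\eps>0$, small in terms of $\gamma$. Fix an even integer $N$, large in terms of $\eps$, and put $a=(\log N)^2$ and $\eta'=\eta e^{-a}$. Let $q$ be a large prime with $H(q)\ge(1+\gamma)u$, where $u=\log q$.

By the Siegel--Walfisz theorem, the primes $p\equiv1\pmod q$ at level $\eps u$ have mass at least $1/(4q)$. Choose a subset $\cA_0$ of them with mass between $1/(4q)$ and $\eta'$. We apply Lemma \ref{grow} repeatedly, with $\eps/2$ in place of $\eps$. After each application we pass to a subset at a single level, which costs a bounded factor in the mass. If necessary, we then discard primes until the mass is at most $\eta'$. Since $N$ is large, this produces sets $\cA_1,\cA_2,\dots$ with
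\[
\min\big(e^{(1-\eps)a}\mu(\cA_j),\ \eta'/2\big)\le\mu(\cA_{j+1})\le\eta' .
\]
The level increases each time by at least $1$ and at most $(N+a+C_2)/e$, so the sets are disjoint. Every $r\in\cA_j$ has $H(r)\ge H(q)+jN$.

Put $J=\lceil u/((1-\eps)a)\rceil$ and $J'=\lfloor\sqrt u\rfloor$. For $j\ge J$ we have $\mu(\cA_j)\ge\eta'/2$. Hence the mass of $\cA=\cA_J\cup\cdots\cup\cA_{J+J'}$ tends to infinity with $q$. Define $x$ by
\[
\log_2x=\eps u+(J+J')(N+a+C_2)/e+1 .
\]
All members of $\cA$ are less than $x$. By \eqref{brun}, all but $o(\pi(x))$ primes $p\le x$ have a prime factor of $p-1$ in $\cA$, and these satisfy
\[
H(p)\ge JN+(1+\gamma)u .
\]
On the other hand,
\[
e\log_2x=JN+u\Big(e\eps+\frac{a+C_2}{(1-\eps)a}+o(1)\Big)\le JN+(1+\gamma/2)u .
\]
Since $\log_2x\ll_\eps u$, there is a constant $\gamma'>0$ such that $H(p)\ge(e+\gamma')\log_2x$ for all but $o(\pi(x))$ primes $p\le x$, as $x$ runs through an unbounded sequence. Thus $H(p)$ does not have normal order $e\log_2p$. \qed

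\end{document}
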